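# Invariant Gibbs dynamics for two-dimensional NLS with rough and white-noise potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure global well-posedness and invariance of the Gibbs measure for the defocusing Wick-ordered NLS with any odd power on any flat two-dimensional torus, in the presence of a rough potential. The potential may be any function in $L^p$ with $p>1$, any distribution in $C^{-1+\varepsilon}$, or spatial white noise. Up to a phase, the solution is the linear evolution plus an $H^s$ remainder with $s>0$, and the truncated flows converge at a polynomial rate. We also prove uniqueness among all weak solutions whose one-time laws are dominated by the Gaussian measure.

## 1. Introduction

### Setting

Let $\mathbb T$ be the quotient of $\mathbb R^2$ by any lattice, with normalized Lebesgue measure. Let $A=-\Delta+V+m$, where the constant $m$ makes $A$ strictly positive. We assume one of the following.

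* **(V1)** $V$ is real and belongs to the Bessel potential space $H^{-\nu,p}$, where $1<p<\infty$ and $0\le\nu<1-1/p$. The operator $A$ is the form sum. This class contains $L^{1+\varepsilon}$, $H^{-1/2+\varepsilon}$ and $C^{-1+\varepsilon}$.
* **(V2)** $V$ is a realization of real white noise, outside a null set, and $-\Delta+V$ is the renormalized Anderson Hamiltonian [AC] (see Section 8).

Put $A_0=1-\Delta$ and
$$S(t)=e^{-itA},\quad S_0(t)=e^{-itA_0},\quad \Pi_N=\mathbf 1_{A\le N^2},\quad P_N=\mathbf 1_{A_0\le N^2},\quad \Pi_\infty=1.$$
Let $\zeta=\sum_n g_ne^{in\cdot x}$, where $n$ runs over the dual lattice and the $g_n$ are independent standard complex Gaussians. Let $\mu$ be the law of $\phi=A^{-1/2}\zeta$. We identify a field with its sequence of coefficients in an eigenbasis of $A$.

The Wick monomials are $W_{a,b}(z;\sigma)=e^{-\sigma\partial\bar\partial}z^a\bar z^b$. For such a $W$, set
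$$W^N(u)=W(\Pi_Nu;\sigma_N),\qquad \sigma_N=\sum_{\langle n\rangle\le N}\langle n\rangle^{-2},\qquad W^\infty=\lim_{N\to\infty}W^N .$$
Fix an integer $r\ge1$ and let $F=W_{r+1,r}$. For $N\le\infty$ we study
$$i\partial_tu=Au+\Pi_NF^N(u).\tag{1.1}$$
For $N=\infty$ this is $i\partial_tu=Au\,+:\!|u|^{2r}u\!:$. Its integral form is
$$\Pi_Ku(t)=S(t)\Pi_Ku(0)-i\int_0^tS(t-t')\Pi_KF^N(u(t'))\,dt'\qquad(K\le N,\ K<\infty).\tag{1.2}$$
The Gibbs measures are
$$d\rho_N=\mathcal Z_N^{-1}e^{-\mathcal R_N}d\mu,\qquad \mathcal R_N=\frac1{r+1}\int W^N_{r+1,r+1}.$$
The limits $W^\infty$ and $\rho=\rho_\infty$ are constructed in Lemma 4. The measures $\rho$ and $\mu$ are equivalent.

For finite $N$, equation (1.1) is a mass-conserving Hamiltonian ODE on $\operatorname{Ran}\Pi_N$ and is linear on the complement. It therefore has a global flow $\Phi_N$, which preserves $\rho_N$.

**Definition.** A *regular $N$-solution* on $[0,T]$ is a process $u$, on any probability space, with two properties:

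* almost surely, $u$ has continuous coefficients and satisfies (1.2);
* the laws of $u(t)$, $0\le t\le T$, have densities bounded in $L^{p_0}(\mu)$ for some $p_0>1$.

### Previous results

For constant $V$, Bourgain [B] constructed the invariant Gibbs dynamics for $r=1$ on the square torus. Fan, Ou, Staffilani and Wang [FOSW] treated $r=1$ on rectangular irrational tori. Oh and Thomann [OT] obtained stationary weak solutions for all $r$, without uniqueness. Deng, Nahmod and Yue [DNY] proved convergence of the truncations and invariance for all $r$ on the square torus.

For nonconstant $V$, the best result I know is that of Lindstrom [L]. It treats $r=1$ and $V\in H^{2+\varepsilon}$ on the square torus, with an $H^s$ remainder and a polynomial convergence rate.

For white-noise potentials, invariant Gibbs dynamics are known for NLS in one dimension [DM] and for the cubic wave equation in two dimensions [BDZ]. The results I know for two-dimensional NLS, such as [DW, Z], require data of positive regularity.

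### The result

Write $u_N(t)=\Pi_N\Phi_N(t)\phi$ for finite $N$, and $u_\infty=u$. Define
$$\vartheta_N(t)=(r+1)\int_0^t\!\!\int_{\mathbb T}W^N_{r,r}(u_N),\qquad U_N(t)=u_N(t)-e^{-i\vartheta_N(t)}S(t)\Pi_N\phi .$$

**Theorem 1.** *Let $\mathbb T$ be any flat two-dimensional torus, let $r\ge1$, and assume (V1) or (V2). There are $s,\gamma>0$ and a measurable map $\phi\mapsto u=\Phi(\cdot)\phi$, defined for $\mu$-almost every $\phi$, with the following properties.*

1. *The function $u$ belongs to $C(\mathbb R;H^{-\varepsilon})$ for every $\varepsilon>0$ and solves (1.2) with $N=\infty$ and $u(0)=\phi$. Moreover $U_\infty\in C(\mathbb R;H^s)$.*
2. *For all $T>0$ and all integers $N\ge1$,*
$$\sup_{|t|\le T}\Big(\|U_N(t)-U_\infty(t)\|_{H^s}+\|u_N(t)-\Pi_Nu(t)\|_{L^2}\Big)\le C(\phi,T)N^{-\gamma}.$$
3. *Each $\Phi(t)$ preserves $\rho$, and $\Phi(t+t')=\Phi(t)\Phi(t')$ almost everywhere.*
4. *Every regular $\infty$-solution $\tilde u$ almost surely satisfies $\tilde u(t)=\Phi(t)\tilde u(0)$ for all $t\in[0,T]$.*

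Compared with [L], the admissible potentials go from $H^{2+\varepsilon}$ down to white noise, the cubic power becomes any odd power, and the torus is arbitrary. As far as I know, part 4 is new even for constant $V$. It shows that the weak solutions of [OT] are the strong solutions of [DNY].

For $r=1$, using the Wick constant $\mathbb E\|\Pi_N\phi\|_2^2$ as in [L] changes only a convergent phase, by Lemma 4(c). We truncate with the spectral projectors of $A$, and our uniqueness class is the one defined above rather than a ball in a Bourgain space. The exponents $s,\gamma$ are not optimized.

### Method

By invariance, the nonlinearity at frequency $M$ has size $M^\varepsilon$ at each time. On a time window of length $M^{-1+\eta}$, the solution at that frequency is therefore close to a *free* Gaussian wave. Such a window is long enough for time averaging to gain a power of $M$. Together with mass conservation, this bounds the growth of small perturbations under $\Phi_K$ by $K^{o(1)}$. We then sum local truncation errors, as in the "Lady Windermere's fan" argument of numerical analysis.

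Several ideas come from earlier work:

* Using invariance while comparing truncations goes back to Bourgain and Bulut [BB].
* The phase $\vartheta_N$ is the gauge of [B, DNY].
* A coupling of the Anderson and standard free fields appears in [BDZ].
* For the noncommutative Khintchine approach to random tensor bounds, see [K].
* The uniqueness class is modelled on the DiPerna–Lions–Ambrosio theory of flows.

## 2. Notation and standard facts

All frequency scales are taken sufficiently large. For dyadic $M$, put $\Delta_M=P_M-P_{M/2}$ and $\widetilde\Pi_M=\Pi_M-\Pi_{M/2}$. Let $Q_R$ be a smooth Fourier cutoff equal to $1$ on $|n|\le2R$ and to $0$ on $|n|\ge4R$. Put $L_\pm=L\pm\sqrt L$ and $d=2r+2$.

Unmarked norms are $L^2$ norms or $L^2$ operator norms, and $C^s=B^s_{\infty,\infty}$. The letter $W$ denotes one of the monomials $W_{a,b}$ with $a,b\le r+1$, or a fixed multiple of one. This family is closed under $\partial$ and $\bar\partial$.

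Exponents $c>0$ depend only on $A,r$ and may change from line to line. Bounds containing $\varepsilon$ hold for every $\varepsilon>0$. Multiplicative constants may also depend on $T$ and on the density bound of a regular solution, but never on a frequency scale.

For a random variable $X$ we write
$$X=\mathcal O(a)\quad\text{if}\quad\|X\|_{L^q(\Omega)}\le Cq^Ca\ \text{ for all }q\ge2.$$
Such bounds can be multiplied, summed and integrated. By Hölder's inequality they survive a change of measure with bounded $L^{p_0}$ density. They imply
$$\mathbb P(|X|>eCq^Ca)\le e^{-q}.\tag{2.1}$$

We use four standard Gaussian facts.

**(G1)** If $E:L^2\to C^s$ has norm $a$, with $0<s<1$, then $\|E\zeta\|_{C^{s/2}}=\mathcal O(a)$. This is Kolmogorov's criterion.

**(G2)** (Maurey–Pisier inequality [P].) Let $\Psi$ be a polynomial map into a finite-dimensional normed space, and let $g,g'$ be independent standard Gaussian vectors. Then
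$$\|\Psi(g)-\mathbb E\Psi(g)\|_{L^q}\le\tfrac\pi2\|d\Psi(g)g'\|_{L^q}.$$

**(G3)** (Noncommutative Khintchine inequality; see [T].) Let $G$ be a centered, jointly Gaussian matrix with at most $k$ rows and columns, $k\ge2$. Suppose that $\mathbb E\|Gf\|^2\le a^2$ and $\mathbb E\|G^*f\|^2\le a^2$ for all unit vectors $f$. Then the $L^q$ norm of $\|G\|$ is at most $Ca\sqrt{q\log k}$.

**(G4)** Let $\phi^0=A_0^{-1/2}\zeta$. Then $\|P_L\phi^0\|_\infty=\mathcal O(\log L)$. For $K\le L$ and $0<s'<s<1$,
$$\|W(P_L\phi^0;\sigma_L)-W(P_K\phi^0;\sigma_K)\|_{C^{-s}}=\mathcal O(K^{-s'}).$$
Indeed, by Wick's theorem the Fourier coefficients of this difference are uncorrelated and have variance $\lesssim(K+|n|)^{-2+\varepsilon}$. Hypercontractivity and Besov embedding give the bound.

## 3. The linear flow

The following proposition is all we use about the potential. It is proved in Section 8.

**Proposition 2.** *Let $D=A^{-1/2}-A_0^{-1/2}$. There is $\kappa\in(0,1/10)$ such that*
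$$\|Df\|_{C^\kappa}\lesssim\|A^{-\kappa}f\|,\tag{A1}$$
$$\|P_L(S(t)-S_0(t))\|+\|\Pi_L(S(t)-S_0(t))\|\lesssim L^{-\kappa}\quad\text{for }|t|\le L^{-1+\kappa}.\tag{A2}$$

In particular, $A$ has compact resolvent.

**Lemma 3.** *Let $|t|\le L^{-1+\kappa}$ and let $s>0$ be sufficiently small. Then:*

(a) $\|\Pi_L(1-P_{L_+})\|+\|(1-\Pi_L)P_{L_-}\|\lesssim L^{-c}$.

(b) $\|\Pi_L\|_{H^{-s}\to L^2}=\|\Pi_L\|_{L^2\to H^s}\lesssim L^s$, *and*
$$\|\Pi_LS(t)-\Pi_LS_0(t)P_{L_+}\|_{H^{-s}\to L^2}\lesssim L^{-c}.$$

(c) $\|\Pi_LS(t)A^{-1/2}-P_LS_0(t)A_0^{-1/2}-D\|_{L^2\to C^s}\lesssim L^{-c}$.

(d) $\|\Pi_L\|_{L^2\to L^\infty}\lesssim L\log L$.

*Proof.* (a) Choose $\chi$ equal to $1$ on $[0,L^2]$ and to $0$ above $L_+^2$, by mollifying at scale $L^{3/2}$ the indicator of an interval of length $O(L^2)$. Then
$$\int|\hat\chi|\lesssim\log L,\qquad\int_{|t|>1/L}|\hat\chi|\lesssim L^{-1}.$$
Fourier inversion and (A2) give $\|\Pi_L(\chi(A)-\chi(A_0))\|\lesssim L^{-c}$. Multiplying on the right by $1-P_{L_+}$ gives the first bound. For the second, put the transition of $\chi$ between $L_-^2$ and $L^2$, and exchange the roles of $A$ and $A_0$.

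(b) By (a) at scale $M/4$,
$$\|\Pi_L\Delta_M\|\lesssim M^{-c}\qquad(M\ge4L).\tag{3.1}$$
Sum (3.1) over these dyadic blocks. On the remaining frequencies, which are $O(L)$, use $\|\Pi_L\|\le1$ for the first claim, and (a) and (A2) for the second.

(c) The operator equals
$$D(\Pi_LS(t)-1)+A_0^{-1/2}Y,\qquad Y=\Pi_LS(t)-P_LS_0(t).$$
By (A1), the first term has norm $\lesssim|t|^\kappa+L^{-2\kappa}$.

On a set $E$ of frequencies of size at most $M$, the norm of $A_0^{-1/2}:L^2\to C^s$ is $\lesssim M^s(\sum_{n\in E}\langle n\rangle^{-2})^{1/2}$. We apply this in three regions.

* Below $L_-$, (a) and (A2) give $\|P_{L_-}Y\|\lesssim L^{-c}$. The contribution is $O(L^{s-c}\log L)$.
* Between $L_-$ and $L_+$, we use $\|Y\|\le2$. The contribution is $O(L^{s-1/4})$.
* Above $L_+$, the dyadic block $M$ contributes $O(M^{s-c})$, by (a) and (3.1).

(d) Part (c) with $t=0$ gives $\|\Pi_LA^{-1/2}\|_{L^2\to L^\infty}\lesssim\log L$, and $\|A^{1/2}\Pi_L\|\le L$. ∎

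## 4. Estimates at a fixed time

For $J\le L$, put $J_0=J^{1/(10d)}$ and
$$h_J=Q_{J_0}DP_J\zeta,\qquad w_{L,J}(t)=S_0(t)(P_L\phi^0+h_J).$$
Thus $w_{L,J}$ is a free wave. The function $h_J$ has frequencies $\langle n\rangle\le J$ and depends only on the $g_n$ with $\langle n\rangle\le J$. Let $\mathbb E_J$ denote conditional expectation given these variables. Averaging over an independent complex Gaussian of variance $\sigma$ applies the operator $e^{\sigma\partial\bar\partial}$. Hence
$$\mathbb E_JW(w_{L,J};\sigma_L)=W(w_{J,J};\sigma_J).\tag{4.1}$$

**Lemma 4.** *Let $\phi=A^{-1/2}\zeta$.*

(a) *For $|t|\le L^{-1+\kappa}$, we have $\|\Pi_LS(t)\phi-w_{L,J}(t)\|_\infty=\mathcal O(J^{-c})$.*

(b) $\|\Pi_L\phi\|_\infty=\mathcal O(\log L)$.

(c) *For every $s>0$, the sequence $W^N(\phi)$, $N\in\mathbb N$, converges almost surely in $C^{-s}$, and $\sup_N\|W^N(\phi)\|_{C^{-s}}$ has all moments. For small $s>s'>0$ and $K\le N\le\infty$,*
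$$\|W^N(\phi)\|_{C^{-s}}=\mathcal O(1),\qquad\|W^N(\phi)-W^K(\phi)\|_{C^{-s}}=\mathcal O(K^{-s'}).$$

(d) *$e^{-\mathcal R_N}\to e^{-\mathcal R_\infty}$ in $L^q(\mu)$ for every finite $q$.*

*Proof.* By (A1), Lemma 3(c) and (G1),
$$\|D\zeta\|_{C^{\kappa/2}}=\mathcal O(1),\qquad\|\Pi_LS(t)\phi-P_LS_0(t)\phi^0-D\zeta\|_\infty=\mathcal O(L^{-c}).\tag{4.2}$$
With (G4), this proves (b).

Splitting with $\Pi_{J/2}$ and using Lemma 3(a) gives $\|A^{-\kappa}(1-P_J)\|\lesssim J^{-c}$. Hence
$$\|D-Q_{J_0}DP_J\|_{L^2\to C^{\kappa/2}}\lesssim J^{-c},$$
and so $\|D\zeta-h_J\|_\infty=\mathcal O(J^{-c})$. Also $\|(S_0(t)-1)h_J\|_\infty\lesssim|t|J_0^3\|h_J\|$. This proves (a).

For (c), use (4.2) to replace $\Pi_K\phi$ by $P_K\phi^0+D\zeta$, and likewise at scale $N$. Expand by the formula
$$W_{a,b}(z+h;\sigma)=\sum_{i,j}\binom ai\binom bjW_{i,j}(z;\sigma)h^{a-i}\bar h^{b-j}.$$
The displayed bounds follow from (G4) and the continuity of the product $C^{-s}\times C^{\kappa/2}\to C^{-s}$ for $s<\kappa/2$. The other claims in (c) follow because $\sum_KK^{-s'q}<\infty$ for large $q$.

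Part (d) is Nelson's argument. We have $\mathcal R_K\ge-C(\log K)^{r+1}$, and $\mathcal R_N-\mathcal R_K=\mathcal O(K^{-c})$ for $N\ge K$. Choose $K$ with $C(\log K)^{r+1}=\lambda-1$. Then (2.1) gives, uniformly in $N$,
$$\mu(\mathcal R_N<-\lambda)\lesssim\exp\big(-e^{c\lambda^{1/(r+1)}}\big).$$
So every power of $e^{-\mathcal R_N}$ is uniformly integrable. ∎

By (d), under $\rho_N$ the process $\Phi_N(t)\phi$ is a regular $N$-solution, with constants uniform in $N$.

If $u$ is any regular $N$-solution, then (b) and (c) hold with $u(t)$ in place of $\phi$. They also hold for $S(t)u(t_0)$, since $S(t)$ preserves $\mu$. By Lemma 3(b), $\|\Pi_LF^N(u(t))\|=\mathcal O(L^\varepsilon)$. Equation (1.2) and the mean value theorem now give, for $L\le N$,
$$\|W^L(u(t_0+t))-W^L(S(t)u(t_0))\|=\mathcal O(|t|L^\varepsilon).\tag{4.3}$$

## 5. Averaging over short time windows

For a window length $\tau$ and a function $G(t,x)$, write
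$$\operatorname{Av}G=\frac1\tau\int_0^\tau G\,dt,\qquad \mathcal I_MG=\operatorname{Av}S_0(-t)P_MG(t),\qquad G^\circ=G-\int_{\mathbb T}G .$$

**Lemma 5.** *Let $M^{-2}\le\tau\le1$ and $J\gtrsim M$. Let $z=S_0(t)(P_L-P_J)\phi^0$, and let $G$ be deterministic.*

(a) $\mathbb E\|\mathcal I_M(zG^\circ)\|^2\lesssim(M\tau)^{-1}\operatorname{Av}\|G\|^2$.

(b) $\mathbb E\|\mathcal I_M(\bar zG)\|^2\lesssim(M\sqrt\tau)^{-1}\operatorname{Av}\|G\|^2$. *The same bound holds for $zG$ if $J\ge M-\tau^{-1/2}$.*

(c) *For $f,f'\in\operatorname{Ran}P_M$,*
$$\operatorname{Av}\|S_0(t)f\cdot S_0(t)f'\|^2\lesssim M\tau^{-1/2}\|f\|^2\|f'\|^2.$$

*Proof.* Suppose that each interval of length $1/\tau$ contains at most $\mathcal N$ of the real numbers $\omega_n$. Majorizing the time average by a Fejér weight and using Schur's test gives the first inequality below. The second is its dual.
$$\operatorname{Av}\Big|\sum_na_ne^{it\omega_n}\Big|^2\lesssim\mathcal N\sum_n|a_n|^2,\qquad\sum_n|\operatorname{Av}(be^{it\omega_n})|^2\lesssim\mathcal N\operatorname{Av}|b|^2.\tag{5.1}$$

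The expectations in (a) and (b) are at most
$$J^{-2}\sum_k\ \sum_{\langle n\rangle>J,\ \langle k\pm n\rangle\le M}\Big|\operatorname{Av}\Big(\hat G(t,k)e^{it(\langle k\pm n\rangle^2\mp\langle n\rangle^2)}\Big)\Big|^2 .$$
The upper sign corresponds to $z$, and $k=0$ is omitted in (a). Fix $k$, so that $n$ lies in a disc of radius $M$. It remains to bound $\mathcal N$.

* For the upper sign and $k\ne0$, the frequency is $2n\cdot k+|k|^2$. An interval of length $1/\tau$ confines $n$ to a strip, so $\mathcal N\lesssim M(1+(\tau|k|)^{-1})\lesssim M/\tau$. This proves (a).
* For the lower sign, the frequency is $2|n-k/2|^2$ plus a constant. Now $n$ is confined to an annulus of width at most $\tau^{-1/2}$, so $\mathcal N\lesssim M\tau^{-1/2}$.
* For the upper sign with $J\ge M-\tau^{-1/2}$, the strip bound gives $\mathcal N\lesssim M\tau^{-1/2}$ when $|k|\ge\tau^{-1/2}$. For smaller $k$ we have $|\langle n\rangle-M|\le\tau^{-1/2}$, which gives the same count.

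The last two cases prove (b). Part (c) follows from Plancherel's theorem, the annulus count and the first inequality in (5.1). ∎

Let $y$ be a field with associated Wick monomials $W$. These are either $W(y;\sigma)$, or $W^N(u)$ when $y=\Pi_Nu$. Define $\alpha(v)=\int y\bar v$ and
$$\mathcal T_1^W(v)=\int W\bar v-\alpha(v)\int\partial W,$$
$$\mathcal T_2^W(v,v')=\int W\bar v\bar v'-\alpha(v)\int\partial W\,\bar v'-\alpha(v')\int\partial W\,\bar v+\alpha(v)\alpha(v')\int\partial^2W .$$
The form $\mathcal T_2^W$ is symmetric, and
$$\int W\bar v^2=\mathcal T_2^W(v,v)+2\alpha(v)\mathcal T_1^{\partial W}(v)+\alpha(v)^2\int\partial^2W.\tag{5.2}$$

For a time-dependent field and a window $[t_0,t_0+\tau]$, set
$$\mathcal X_M=\max_W\sup_{\|f\|,\|f'\|\le1}\Big(|\operatorname{Av}\mathcal T_1^W(v)|+|\operatorname{Av}\mathcal T_2^W(v,v')|\Big).$$
Here $v=S_0(t)\Delta_Mf$ and $v'=S_0(t)P_Mf'$, and the field is evaluated at time $t_0+t$. From now on, fix $\eta=\kappa/4$ and $\tau_M=M^{-1+\eta}$.

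**Proposition 6.** *Let $u$ be a regular $N$-solution, let $M\le4N$ be dyadic, and let $\tau_M/2\le\tau\le2\tau_M$. On any window of length $\tau$ in $[0,T]$, the field $\Pi_Nu$ satisfies $\mathcal X_M=\mathcal O(M^{-c})$.*

*Proof.* Put $L=\min(N,M^{1+\eta})$ and $J=M/(8d)$. Then $J\le L$ and $\tau\le L^{-1+\kappa}$. All $\mathcal O$ bounds below include the supremum over $f,f'$.

**Step 1: reduction to a free wave.** Each factor in $\mathcal T_1,\mathcal T_2$ pairs a Wick monomial with one of $1,\bar v,\bar v',\bar v\bar v'$. These test functions have $L^1$ norm at most $1$ and frequencies at most $2M$. Each factor is therefore bounded by $CM^s\|W\|_{C^{-s}}$, and so is $\mathcal O(M^\varepsilon)$. We make three replacements.

First replace $W^N(u)$ by $W^L(u)$. If $L<N$, each factor changes by $\mathcal O(M^sL^{-s'})$. This is $\mathcal O(M^{-c})$ when $s'$ is close to $s$.

Next replace $W^L(u(t_0+t))$ by $W^L(S(t)u(t_0))$. By (4.3) and Lemma 5(c), the average of $\int W\bar v\bar v'$ changes by
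$$\mathcal O\big(\tau M^\varepsilon(M\tau^{-1/2})^{1/2}\big)=\mathcal O(M^{-1/5}).$$
All other factors change by $\mathcal O(\tau M^\varepsilon)$.

The resulting expression depends only on $u(t_0)$. By the density bound, it suffices to estimate it when $u(t_0)=A^{-1/2}\zeta$. Lemma 4(a) then lets us replace the field by $w=w_{L,J}$, with monomials $W(w;\sigma_L)$.

On the window, $\|w(t)\|_\infty=\mathcal O(\log M)$. Since $w,v,v'$ are free waves, $\alpha(v)$ and $\alpha(v')$ are now constant in time.

**Step 2: the conditional mean.** Write $w=w_{J,J}+z$ and $W_{\rm lo}=W(w_{J,J};\sigma_J)$. Then $\alpha(v)=\int z\bar v$, and
$$\mathbb E_J\Big|\int z\bar v\Big|^2+\mathbb E_J\Big|\int z\bar v'\Big|^2\le2J^{-2}.$$
By conditional Cauchy–Schwarz, every term containing one of these two factors has conditional mean $\mathcal O(M^{-1+\varepsilon})$.

Apply (4.1) to the remaining terms. The functions $W_{\rm lo}$ and $\partial W_{\rm lo}$ have spatial frequencies at most $M/8$, so they are orthogonal to $v$. The only term left is
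$$\Psi(t)=\int W_{\rm lo}\bar v\bar v'.$$
All its time frequencies are at least $M^2/4-dJ^2\ge M^2/8$. Thus $k*\Psi$ is a primitive of $\Psi$, for a fixed kernel $k$ with $\|k\|_{L^1(\mathbb R)}\lesssim M^{-2}$.

For every $t\in\mathbb R$ we have $\|S_0(t)h_J\|_\infty\lesssim J_0\|h_J\|$, and hence
$$|\Psi(t)|\le\|W_{\rm lo}(t)\|_\infty=\mathcal O(M^{1/5}).$$
It follows that $\operatorname{Av}\Psi=\mathcal O(\tau^{-1}M^{-2+1/5})$. Therefore $\mathbb E_J\operatorname{Av}\mathcal T_j^W=\mathcal O(M^{-1/2})$ for $j=1,2$.

**Step 3: the fluctuation.** Apply (G2) to the Gaussians in $z$, conditionally on the others. It suffices to bound the derivatives of the averaged forms in the direction of an independent copy $z'$ of $z$. Put
$$G_1=\partial W(w;\sigma_L),\quad G_2=\bar\partial W(w;\sigma_L),\quad\Xi=z'G_1+\bar z'G_2,\quad\alpha'(v)=\int z'\bar v,$$
and define
$$\mathcal D_0^W=\int\Xi,\qquad\mathcal D_1^W(v)=\int\Xi\bar v-\alpha'(v)\int G_1,$$
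$$\mathcal D_2^W(v,v')=\int\Xi\bar v\bar v'-\alpha'(v)\int G_1\bar v'-\alpha'(v')\int G_1\bar v.$$
By the product rule, the derivative of $\mathcal T_1^W$ is $\mathcal D_1^W(v)-\alpha(v)\mathcal D_0^{\partial W}$. The derivative of $\mathcal T_2^W$ is
$$\mathcal D_2^W(v,v')-\alpha(v)\mathcal D_1^{\partial W}(v')-\alpha(v')\mathcal D_1^{\partial W}(v)+\alpha(v)\alpha(v')\mathcal D_0^{\partial^2W}.$$
The factors $\alpha$ are constant in time and are $\mathcal O(\log M)$. So it suffices to bound each $\operatorname{Av}\mathcal D_j^W$, where we now let both $v(0)$ and $v'(0)$ range over the unit ball of $\operatorname{Ran}P_M$.

Condition on $w$. These forms are then centered Gaussian. Put $b^2=\operatorname{Av}(\|G_1\|_\infty^2+\|G_2\|_\infty^2)$, so that $b=\mathcal O(M^\varepsilon)$.

* The scalar $\operatorname{Av}\mathcal D_0^W$ has variance $\lesssim M^{-2}b^2$.
* The functional $\operatorname{Av}\mathcal D_1^W$ is represented by the vector $\mathcal I_M(z'G_1^\circ+\bar z'G_2)$.
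* For fixed $v'$, the functional $\operatorname{Av}\mathcal D_2^W(\cdot,v')$ is represented by
$$\mathcal I_M\big(z'(G_1\bar v')^\circ+\bar z'G_2\bar v'\big)-\alpha'(v')\mathcal I_MG_1.$$

By Lemma 5(a),(b) and the bound $\mathbb E|\alpha'(v')|^2\le J^{-2}$, both vectors have mean square norm $\lesssim M^{-\eta}b^2$. By symmetry, the same bound holds for $\mathcal D_2^W$ with $v$ fixed. Now (G3) shows that all three forms have norm $\mathcal O(M^{-\eta/2+\varepsilon})$. ∎

The next lemma bounds the local truncation error.

**Lemma 7.** *Let $u$ be a regular $N$-solution, let $K\le N$, and let $\tau\simeq K^{-3/2}$. Then*
$$\big\|\operatorname{Av}S(-t)\Pi_K\big[F^N(u(t_0+t))-F^K(S(t)u(t_0))\big]\big\|=\mathcal O(K^{-c}).$$

*Proof.* By Lemmas 3(b) and 4(c), it suffices to bound $\mathcal I_{K_+}$ applied to the bracket. Let $L=\min(N,K^{1+\eta})$. As in Step 1 above, Lemma 4(c), (4.3), the density bound and Lemma 4(a) reduce this to bounding
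$$\mathcal I_{K_+}\big[F(w_{L,K};\sigma_L)-F(w_{K,K};\sigma_K)\big].$$
By (4.1), the second term is the conditional mean of the first. By (G2), it suffices to bound $\mathcal I_{K_+}(z'\partial F+\bar z'\bar\partial F)$, where $z'$ is an independent copy of $w_{L,K}-w_{K,K}$.

Since $K\ge K_+-\tau^{-1/2}$, both parts of Lemma 5(b) apply conditionally on $w_{L,K}$. With (G3), they give the bound $\mathcal O(K^{-1/8+\varepsilon})$. ∎

## 6. Stability of the truncated flow

Fix $T$, let $K$ be a large integer, and put $\ell=\log K$. Call an event *negligible* if its probability is $O(K^{-a})$ for every $a$. By (2.1), a variable that is $\mathcal O(b)$ is at most $\ell^Cb$ outside a negligible event. This holds simultaneously for polynomially many such variables.

Every regular $N$-solution with $N\ge K$ satisfies
$$\sup_{0\le t\le T}\|\Pi_Ku(t)\|_\infty=\mathcal O(\ell^C).\tag{6.1}$$
To see this, take a time grid of spacing $K^{-8}$. The maximum over the grid is $\mathcal O(\ell^C)$, by Lemma 4(b) with moments of order $q+\ell$. The equation and Lemma 3(d) give $\|\partial_t\Pi_Ku\|_{L^2_tL^\infty_x}=\mathcal O(K^4)$. So the largest oscillation between grid points is $\mathcal O(1)$.

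Let $c_1$ be the exponent in Proposition 6. Call $\psi\in\operatorname{Ran}\Pi_K$ *good* if $y(t)=\Phi_K(t)\psi$ satisfies both of the following conditions:

* $\sup_{0\le t\le T}\|y(t)\|_\infty\le\ell^{C_1}$;
* $\mathcal X_M\le\ell^{C_1}M^{-c_1}$ on every window $[j\tau_M,(j+1)\tau_M]\subset[0,T]$, for every dyadic $M$ with $\ell\le M\le4K$.

**Lemma 8.** *If $C_1$ is large enough, the event $E$ that $\Pi_K\phi$ is not good is $\mu$-negligible.*

*Proof.* Take $q=\ell^{C_0}$, with $C_0\ge2$ so large that $\{\mathcal R_K>q/2\}$ is $\mu$-negligible. This is possible because $\mathcal R_K=\mathcal O(1)$. Apply (6.1), Proposition 6 and (2.1) under the invariant measure $\rho_K$. For large $C_1$ they give $\rho_K(E)\lesssim K^Ce^{-q}$. Finally,
$$\mu(E)\le\mathcal Z_Ke^{q/2}\rho_K(E)+\mu(\mathcal R_K>q/2).\qquad∎$$

Let $R$ be dyadic with $R\simeq\ell^{C_2}$, where $C_2\ge1$ is chosen in the next proof. Put
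$$\Theta(y)=\Big(1+\sum_{a,b\le r+1}\|Q_RW_{a,b}^K(y)\|_\infty\Big)^3.$$

**Proposition 9.** *Let $\psi$ be good, let $y(t)=\Phi_K(t)\psi$, and suppose that $\int_0^{T'}\Theta(y)\,dt\le\ell^{1/4}$ for some $T'\le T$. If $\psi'\in\operatorname{Ran}\Pi_K$ and $\|\psi'-\psi\|\le K^{-4/3}$, then*
$$\|\Phi_K(t)\psi'-y(t)\|\le\exp(\ell^{4/5})\|\psi'-\psi\|\qquad(0\le t\le T').$$

*Proof.* Let $v=\Phi_K(t)\psi'-y$. Since $\exp(\ell^{4/5})K^{-4/3}<K^{-5/4}$, by continuity it suffices to prove the estimate while $\|v\|\le K^{-5/4}$. Lemma 3(d) then gives $\|v\|_\infty\le K^{-1/5}$. With $B=\bar\partial F$, Taylor's formula gives, pointwise,
$$F^K(y+v)-F^K(y)=\partial F\,v+B\bar v+O(\ell^C|v|^2).$$
In this proof the exponents $C$ do not depend on $C_2$.

Write $\alpha(t)=\int y\bar v$. The linear flow preserves this pairing. Duhamel's formula therefore gives, for $0\le t\le\ell^{-C}$,
$$\|v(t_0+t)-S(t)v(t_0)\|+|\alpha(t_0+t)-\alpha(t_0)|\le\ell^Ct\|v(t_0)\|.\tag{6.2}$$

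The function $\partial F=(r+1)W_{r,r}$ is real. Hence, by (5.2),
$$\frac12\frac d{dt}\|v\|^2=\operatorname{Im}\mathcal Q(v)+\operatorname{Im}\Big(\alpha^2\int\partial^2B\Big)+O(\|v\|^2),\tag{6.3}$$
where $\mathcal Q(f)=\mathcal T_2^B(f,f)+2\alpha(t)\mathcal T_1^{\partial B}(f)$.

*The term with $\alpha^2$.* The function $\partial^2B=r^2(r+1)W_{r-1,r-1}$ is real, so this term equals $2\operatorname{Re}\alpha\operatorname{Im}\alpha\int\partial^2B$. Both solutions conserve mass, so $2\operatorname{Re}\alpha+\|v\|^2$ is constant. Thus
$$|\operatorname{Re}\alpha(t)|\le\ell^C\|v(0)\|+\|v(t)\|^2.$$
Since $|\alpha|\le\ell^C\|v\|$, we obtain
$$\Big|\operatorname{Im}\Big(\alpha^2\int\partial^2B\Big)\Big|\le\ell^C\|v(0)\|^2+\|v\|^2.\tag{6.4}$$

*Decomposition of $\mathcal Q$.* Lemma 3(a) gives $\|(1-P_{2K})v\|\lesssim K^{-c}\|v\|$. Therefore
$$\mathcal Q(v)=\mathcal Q(P_Rv)+\sum_{R<M\le4K}\mathcal Q_M+O(\|v\|^2),$$
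where $M$ is dyadic and
$$\mathcal Q_M=\mathcal T_2^B\big(\Delta_Mv,(P_M+P_{M/2})v\big)+2\alpha(t)\mathcal T_1^{\partial B}(\Delta_Mv).$$

*Low frequencies.* In the forms evaluated at $P_Rv$, each monomial $W$ can be replaced by $Q_RW$. Also
$$\|y\|^2=\sigma_K+\int W^K_{1,1}(y)\lesssim\ell+\Theta(y)^{1/3}.$$
Using $|\alpha|\le\|y\|\|v\|$, we get
$$|\mathcal Q(P_Rv)|\lesssim\ell^{1/2}\Theta(y)\|v\|^2.\tag{6.5}$$

*High frequencies.* Let $M>R$, and consider the window starting at $t_0=j\tau_M$. If $C_2$ is large, (6.2) shows that $\|v\|\simeq\|v(t_0)\|$ on this window. By (6.2) and (A2),
$$\|P_Mv(t_0+t)-S_0(t)P_Mv(t_0)\|\le\ell^CM^{-\kappa}\|v(t_0)\|.$$
In $\mathcal Q_M$, replace $P_Mv$ by this free wave and replace $\alpha(t)$ by $\alpha(t_0)$. The error is at most $\ell^CM^{-c}\|v(t_0)\|^2$. Since $\psi$ is good, the average of the resulting expression over the window obeys the same bound.

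On a final incomplete window, use $|\mathcal Q_M|\le\ell^C\|v\|^2$ instead. Summing over the windows gives
$$\Big|\int_0^t\mathcal Q_M\Big|\le\ell^CM^{-c}\Big(\int_0^t\|v\|^2+\|v(t)\|^2\Big).\tag{6.6}$$

Choose $C_2$ so large that $\sum_{M>R}\ell^CM^{-c}\le1/4$. Integrating (6.3) and using (6.4)–(6.6), we find
$$\|v(t)\|^2\le\ell^C\|v(0)\|^2+C\ell^{1/2}\int_0^t\Theta(y)\|v\|^2.$$
Gronwall's inequality gives $\|v(t)\|^2\le\ell^Ce^{C\ell^{3/4}}\|v(0)\|^2$. This proves the claim for large $K$. ∎

## 7. Proof of Theorem 1

### Comparison with the truncated flow

Fix $s_1=1/(30C_2)$ and set
$$\Lambda(\phi)=\Big(1+\sup_{K\in\mathbb N}\sum_{a,b\le r+1}\|W^K_{a,b}(\phi)\|_{C^{-s_1}}\Big)^3.$$
By Lemma 4(c), $\Lambda$ has all moments. By the choice of $s_1$, we have $\Theta(\Pi_K\phi)\lesssim\ell^{1/10}\Lambda(\phi)$.

**Proposition 10.** *There is $\delta>0$, depending only on $A,r$, with the following property. Let $u$ be a regular $N$-solution and let $K\le N$. Outside a negligible event, the bound $\int_0^T\Lambda(u(t))\,dt\le\ell^{1/10}$ implies*
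$$\sup_{0\le t\le T}\|\Pi_Ku(t)-\Phi_K(t)\Pi_Ku(0)\|\le K^{-\delta}.\tag{7.1}$$

*Proof.* Put $n=\lceil K^{3/2}\rceil$, $\tau=T/n$ and $t_j=j\tau$. For $t\ge t_j$, let
$$y_j(t)=\Phi_K(t-t_j)\Pi_Ku(t_j).$$
Choose $\delta<1/10$ with $3\delta$ smaller than the exponent in Lemma 7. Outside a negligible event, all of the following hold:

* every $\Pi_Ku(t_j)$ is good, by Lemma 8 and the density bound;
* $\sup_t\|\Pi_Ku\|_\infty\le\ell^C$ and $\|\Pi_KF^N(u)\|_{L^2_tL^2_x}\le K^{1/4}$;
* the quantity in Lemma 7 is at most $K^{-3\delta}$ for every $t_0=t_j$ with $j<n$.

Let $t\in[t_j,t_{j+1}]$. The difference $y_j(t)-S(t-t_j)\Pi_Ku(t_j)$ has $L^2$ norm at most $\ell^C\tau$. By Lemma 3(d), its supremum norm is at most $1$. Hence
$$\|F^K(y_j(t))-F^K(S(t-t_j)u(t_j))\|\le\ell^C\tau.$$
Subtracting the Duhamel formulas for $\Pi_Ku$ and $y_j$ now gives
$$\|y_{j+1}(t_{j+1})-y_j(t_{j+1})\|\le2\tau K^{-3\delta}.\tag{7.2}$$
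The same formulas and Cauchy–Schwarz in time give
$$\sup_{[t_j,t_{j+1}]}\|y_j-\Pi_Ku\|\le\tau^{1/2}K^{1/4}+\ell^C\tau\le K^{-1/3}.\tag{7.3}$$

We prove by downward induction on $j$ that
$$\sup_{[t_j,T]}\|y_j-\Pi_Ku\|\le K^{-\delta}.$$
This is trivial for $j=n$. Suppose that it holds for every index $k>j$. For such $k$,
$$\|Q_R(W^K(y_k)-W^K(u))\|_\infty\lesssim R\ell^CK^{-\delta}\le1\quad\text{on }[t_k,T].$$
Therefore $\int_{t_k}^T\Theta(y_k)\lesssim\ell^{1/5}$, and Proposition 9 applies with $\psi=\Pi_Ku(t_k)$ and $\psi'=y_{k-1}(t_k)$. By (7.2),
$$\|y_k(t)-y_{k-1}(t)\|\le\tau K^{-2\delta}\qquad(t_k\le t\le T).$$
For $t\in[t_i,t_{i+1}]$ with $i\ge j$, sum this over $j<k\le i$ and add (7.3) for the index $i$. We obtain
$$\|y_j(t)-\Pi_Ku(t)\|\le TK^{-2\delta}+K^{-1/3}\le K^{-\delta}.$$
This closes the induction. The case $j=0$ is (7.1). ∎

We now prove the theorem on $[0,T]$. Negative times are treated in the same way. We then intersect the full-measure sets over integer $T$.

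### Existence and invariance

For dyadic $K$, let $E_K$ be the set of data for which
$$\sup_{[0,T]}\|\Pi_Ku_{2K}-u_K\|>K^{-\delta}.$$
Apply Proposition 10 under $\rho_{2K}$, together with Markov's inequality for the twentieth moment of $\int_0^T\Lambda$. This gives $\rho_{2K}(E_K)\lesssim(\log K)^{-2}$, which is summable over dyadic $K$.

On the set $\{\sup_N\mathcal R_N\le\lambda\}$ we have $\mu\le Ce^\lambda\rho_{2K}$. As $\lambda\to\infty$, these sets exhaust a set of full measure. By Borel–Cantelli, $\mu$-almost every $\phi$ lies in only finitely many $E_K$. Thus, for each $L$, the sequence $\Pi_Lu_K$ converges uniformly on $[0,T]$ along dyadic $K$. The limits define $u=\Phi(\cdot)\phi$.

By Lemma 4(d), $\rho_K\to\rho$ in total variation. Test the invariance of $\rho_K$ against bounded continuous functions of finitely many coefficients, and pass to the limit. This shows that $\Phi(t)$ preserves $\rho$.

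To pass to the limit in (1.2), write
$$F^K(u_K)-F^\infty(u)=(F^K-F^L)(u_K)+\big(F^L(u_K)-F^L(u)\big)+(F^L-F^\infty)(u).$$
In $L^1([0,T];H^{-s})$, the first term is $\mathcal O(L^{-c})$ under $\rho_K$, and the third is $\mathcal O(L^{-c})$ under $\rho$. The middle term tends to zero almost surely for fixed $L$. So the left side tends to zero in $\rho$-probability. By Lemma 3(b), $u$ satisfies (1.2). It is therefore a regular $\infty$-solution under $\rho$.

### Uniqueness

Let $\tilde u$ be any regular $\infty$-solution. Then $\int_0^T\Lambda(\tilde u)<\infty$ almost surely. By Proposition 10 and Borel–Cantelli, almost surely $\tilde u$ satisfies (7.1) for all large integers $K$. Letting $K\to\infty$ gives $\tilde u(t)=\Phi(t)\tilde u(0)$, which is part 4.

Applying this to $t\mapsto\Phi(t+t')\phi$ completes part 3. Applying it to $u$ itself shows that, almost surely,
$$\sup_{[0,T]}\|\Pi_Nu-u_N\|\le N^{-\delta}\quad\text{for all large integers }N.\tag{7.4}$$

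### Smoothing

Work under $\rho$. Write $\vartheta=\vartheta_\infty$ and $G=F^\infty(u)-\vartheta'u$. Then
$$\vartheta'(t)=\mathcal O(1),\qquad\|G(t)\|_{H^{-\varepsilon}}=\mathcal O(1),\qquad\int G\bar v=\mathcal T_1^F(v).$$
For dyadic $K$, equation (1.2) gives
$$\|\widetilde\Pi_KU_\infty(t)\|=\Big\|\int_0^te^{i\vartheta(t')}\widetilde\Pi_KS(-t')G(t')\,dt'\Big\|.$$

Split the integral into windows of length $\tau=\tau_K$. On the window starting at $t_0$, factor out the unitary operator $e^{i\vartheta(t_0)}S(-t_0)$. Freezing the phase costs $\mathcal O(\tau^2K^\varepsilon)$. By Lemma 3(a),(b), for $0\le t\le\tau$ and small $s$,
$$\big\|\widetilde\Pi_KS(-t)-\widetilde\Pi_KS_0(-t)(\Delta_{K/2}+\Delta_K+\Delta_{2K})\big\|_{H^{-s}\to L^2}\lesssim K^{-c}.$$
Proposition 6 now bounds the contribution of each full window by $\mathcal O(\tau K^{-c})$. An incomplete window contributes at most
$$\tau^{1/2}\|\widetilde\Pi_KG\|_{L^2([0,T];L^2)}=\mathcal O(K^{-c}).$$
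Therefore
$$\sup_{[0,T]}\|\widetilde\Pi_KU_\infty\|=\mathcal O(K^{-c}).$$
For small $s>0$, Lemma 3(b) and Borel–Cantelli show that almost surely $U_\infty\in C([0,T];H^s)$ and
$$\sup_{[0,T]}\|(1-\Pi_N)U_\infty\|_{H^s}\le C(\phi,T)N^{-c}.\tag{7.5}$$

For small $\varepsilon$, Lemma 3(a) gives $\|\widetilde\Pi_K\|_{L^2\to H^{-\varepsilon}}\lesssim K^{-\varepsilon}$. Since $\|\widetilde\Pi_K\phi\|=\mathcal O(\log K)$, we also have $S(\cdot)\phi\in C(\mathbb R;H^{-\varepsilon})$ almost surely. This proves part 1.

### The rate of convergence

By (6.1) and Lemma 8, almost surely both $\Pi_Nu$ and $u_N$ are bounded by $(\log N)^C$ on $[0,T]\times\mathbb T$ for all large $N$. Compare $\vartheta$ and $\vartheta_N$ through the intermediate quantity $W^N_{r,r}(u)$. Lemma 4(c), Borel–Cantelli and (7.4) give
$$\sup_{[0,T]}|\vartheta-\vartheta_N|\le C(\phi,T)N^{-c}.$$
Finally,
$$U_\infty-U_N=(1-\Pi_N)U_\infty+(\Pi_Nu-u_N)-(e^{-i\vartheta}-e^{-i\vartheta_N})S(t)\Pi_N\phi.$$
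The first term is bounded by (7.5). The other two lie in $\operatorname{Ran}\Pi_N$ and are $O(N^{-c})$ in $L^2$, so they are $O(N^{s-c})$ in $H^s$. Taking $s$ small proves part 2. ∎

## 8. Proof of Proposition 2

### The operators

**Case (V1).** Let $p'=p/(p-1)$. The fractional Leibniz rule gives
$$|\langle V,f\bar g\rangle|\lesssim\|f\|_{H^{\nu,2p'}}\|g\|_{L^{2p'}}+\|f\|_{L^{2p'}}\|g\|_{H^{\nu,2p'}}.\tag{8.1}$$
By Sobolev embedding, $V:H^a\to H^{-a}$ is bounded for $a=\nu+1/p<1$. So $A$ is well defined, with form domain $H^1$.

**Case (V2).** We use the exponential transform of Hairer and Labbé [HL], as in [DW]. Let $\xi$ be the white noise and put $\xi_n=P_n\xi$. Let $X_n$ be the mean-zero solution of $\Delta X_n=\xi_n-\hat\xi(0)$. Put
$$c_n=\mathbb E|\nabla X_n|^2=O(\log n),\qquad Z_n=\hat\xi(0)+c_n-|\nabla X_n|^2.$$
The computation in (G4) and Borel–Cantelli give limits $X,Z$ such that, almost surely,
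$$\|X_n-X\|_{C^{9/10}}+\|Z_n-Z\|_{C^{-1/10}}\lesssim n^{-c}$$
(compare [DW, Lemma 2.1]). Define
$$\mathcal L=-\nabla\cdot e^{2X}\nabla+(Z+m)e^{2X}:H^1\to H^{-1}.$$
Its zeroth-order part is a bounded form on $H^{1/4}$. The operator $A=e^{-X}\mathcal Le^{-X}$ is defined by the corresponding closed form on $e^XH^1$. Since $A$ is strictly positive, $\mathcal L$ is coercive.

The same construction with $X_n,Z_n$ gives $A_n=-\Delta+\xi_n+c_n+m$. Since $A^{-1}=e^X\mathcal L^{-1}e^X$, for large $n$ we have
$$\|A_n^{-1}-A^{-1}\|\lesssim n^{-c}.\tag{8.2}$$
In particular, $A$ is the usual renormalized Anderson Hamiltonian, shifted by $m$.

### Proof of (A1)

We first find $\beta,\theta\in(0,1)$ with $2\theta<1+\beta$ such that
$$\|(A-A_0)f\|_{C^{\beta-2}}\lesssim\|A^\theta f\|\qquad(f\in\operatorname{Dom}A).\tag{8.3}$$
In case (V1), take $\theta=1/2$ and $\beta=1-a$, and use the embedding $H^{-a}\subset C^{-a-1}$.

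In case (V2), let $g=e^{-X}f$. Then $\|g\|_{H^1}\lesssim\|A^{1/2}f\|$, and
$$-\nabla\cdot e^{2X}\nabla g=e^XAf-(Z+m)e^{2X}g.$$
The right side has $H^{-1/4}$ norm $\lesssim\|Af\|$. Subtract this equation from its translate by $h$, and test against $g(\cdot+h)-g$. This gives
$$\|\nabla g(\cdot+h)-\nabla g\|\lesssim|h|^{3/4}\|Af\|.$$
Hence $\|g\|_{H^{3/2}}\lesssim\|Af\|$. By interpolation, $\|g\|_{H^{5/4}}\lesssim\|A^{3/4}f\|$.

The product rule gives
$$(A-A_0)f=\big(\Delta e^X+(Z+m-1)e^X\big)g.$$
The bracket lies in $C^{-11/10}$. Multiplication maps $C^{-11/10}\times H^{5/4}$ continuously into $C^{-11/10}$: the two paraproducts are controlled by $\|g\|_\infty$, and the resonant term lies in $H^{3/20}$. So (8.3) holds with $\beta=9/10$ and $\theta=3/4$.

In both cases,
$$D=-\frac1\pi\int_0^\infty\lambda^{-1/2}(A_0+\lambda)^{-1}(A-A_0)(A+\lambda)^{-1}\,d\lambda.$$
For small $\kappa$,
$$\|(A_0+\lambda)^{-1}\|_{C^{\beta-2}\to C^\kappa}\lesssim\langle\lambda\rangle^{-(\beta-\kappa)/2},\qquad\|A^{\theta+\kappa}(A+\lambda)^{-1}\|\lesssim\langle\lambda\rangle^{\theta+\kappa-1}.$$
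The integral converges when $2\theta+3\kappa<1+\beta$. This proves (A1).

### Proof of (A2)

We may take $L$ to be an integer. Fix a small $\varepsilon_0>0$ and put
$$\Gamma=L^{1-\varepsilon_0},\qquad\tilde L=L\log L,\qquad f_t(z)=e^{-itz}e^{-z^2/L^4}.$$
We have
$$f_0(A_0)(S(t)-S_0(t))=(f_0(A_0)-f_0(A))S(t)+f_t(A)-f_t(A_0),$$
and $\|P_Lf_0(A_0)^{-1}\|\le e$. The same statements hold with $A$ and $A_0$ exchanged and $\Pi_L$ in place of $P_L$. It therefore suffices to prove
$$\|f_t(A)-f_t(A_0)\|\lesssim L^{-c}\qquad(|t|\le1/\Gamma).\tag{8.4}$$

Let $a_x=|A_0-x-i\Gamma|^{-1/2}$. Suppose that $A'=A_0+V'$ is a form sum and that
$$b:=\sup_{|x|\le\tilde L^2}\|a_xV'a_x\|\le\tfrac12.$$
For $z=x\pm i\Gamma$, we have $(A'-z)^{-1}=a_x(\mathcal U+a_xV'a_x)^{-1}a_x$, where $\mathcal U=(A_0-z)/|A_0-z|$ is unitary. Thus, for $|x|\le\tilde L^2$,
$$\big|\langle[(A'-z)^{-1}-(A_0-z)^{-1}]f,g\rangle\big|\le2b\|a_xf\|\|a_xg\|.$$
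The spectral theorem gives $\int_{|x|\le\tilde L^2}\|a_xf\|^2dx\lesssim(\log L)\|f\|^2$.

Apply Cauchy's formula on the lines $\operatorname{Im}z=\pm\Gamma$, where $|f_t(z)|\lesssim e^{-x^2/L^4}$. For $|x|>\tilde L^2$, use the trivial resolvent bound $1/\Gamma$. We obtain
$$\|f_t(A')-f_t(A_0)\|\lesssim b\log L+L^{-1}.\tag{8.5}$$

It remains to estimate $b$. There are $O(j)$ frequencies $k$ with $j\le\langle k\rangle<j+1$. Hence, for $|x|\le\tilde L^2$ and any fixed $C$,
$$\|a_x\|^2\le\Gamma^{-1},\qquad\sum_{\langle k\rangle\le L^C}a_x(k)^2\lesssim\tilde L/\Gamma+\log L\lesssim L^{2\varepsilon_0}.\tag{8.6}$$

**Case (V1).** Interpolating the $L^2\to L^2$ and $L^2\to L^\infty$ bounds supplied by (8.6) gives
$$\|a_xP_{2\tilde L}\|_{L^2\to L^{2p'}}\lesssim L^{-1/(2p')+\varepsilon_0}.$$
Above frequency $2\tilde L$ we have $a_x(k)\lesssim\langle k\rangle^{-1}$, and we use the embedding $H^{\sigma+1/p}\subset H^{\sigma,2p'}$. Together these give
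$$\|a_x\|_{L^2\to H^{\sigma,2p'}}\lesssim L^{\sigma-1/(2p')+2\varepsilon_0}\qquad(\sigma=0,\nu).$$
By (8.1), applied to $V'=V+m-1$, we get $b\lesssim L^{\nu-1/p'+4\varepsilon_0}$. This is a negative power of $L$ when $\varepsilon_0$ is small. So (8.5) proves (8.4).

**Case (V2).** For $|\operatorname{Im}z|=\Gamma$, the resolvent identity gives
$$\|(A-z)^{-1}-(A_n-z)^{-1}\|\le(1+|z|/\Gamma)^2\|A^{-1}-A_n^{-1}\|.$$
Take $n=L^{C_3}$, with $C_3$ a sufficiently large fixed integer. Then (8.2) and Cauchy's formula give $\|f_t(A)-f_t(A_n)\|\lesssim L^{-1}$.

We apply (8.5) to $A'=A_n$, for which $V'=\xi_n+c_n+m-1$. The constant part contributes $O(\Gamma^{-1}\log L)$ to $b$. Put $\tilde a_x=a_xP_{n^2}$. Since $\|a_x-\tilde a_x\|\lesssim n^{-2}$ and $\|\xi_n\|_\infty=\mathcal O(n^{3/2})$, replacing $a_x$ by $\tilde a_x$ costs $\mathcal O(n^{-1/2})$.

The matrix $\tilde a_x\xi_n\tilde a_x$ is self-adjoint and Gaussian. By (8.6), for every unit vector $f$,
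$$\mathbb E\|\tilde a_x\xi_n\tilde a_xf\|^2\lesssim\sum_{\langle k\rangle\le n^2}a_x(k)^2\|a_xf\|^2\lesssim L^{-1+3\varepsilon_0}.$$
For small $\varepsilon_0$, (G3) therefore gives $\|a_x\xi_na_x\|=\mathcal O(L^{-1/3})$.

The symbol $a_x$ changes by a bounded factor when $x$ changes by at most $1$, so it suffices to consider integer $x$. A union bound and Borel–Cantelli give, almost surely, $b\lesssim L^{-1/4}$ for all large $L$. Now (8.5) proves (8.4). Decreasing $\kappa$ if necessary completes the proof. ∎
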